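\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\HH}{\mathbb{H}^3}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\bt}{b_1^{(2)}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{que}{Question}[section]
\newtheorem{remark}{Remark}[section]

\title{Upper bounds on volume for hyperbolic $3$-manifolds of bounded rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the volume of a finite volume hyperbolic $3$-manifold is bounded above in terms of the rank of its fundamental group and a lower bound for its Cheeger constant. Biringer and Souto proved this for closed manifolds with a lower bound on the injectivity radius, and we remove that hypothesis. As an application, the arithmetic hyperbolic $3$-manifolds of a given rank fall into finitely many commensurability classes, and only finitely many of them are congruence.
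\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The rank of a manifold is the least number of elements that generate its fundamental group. For hyperbolic $3$-manifolds a bound on the volume gives a bound on the rank, but not conversely: the cyclic covers of a surface bundle have bounded rank and arbitrarily large volume. These covers are long and narrow, in the sense that a surface of bounded area cuts them in half. One expects narrowness to be the only way in which the volume can escape control by the rank. Biringer and Souto \cite{BS11} confirmed this for closed manifolds whose injectivity radius is bounded below. Here we prove it in general, allowing short geodesics and cusps. Since maximal arithmetic orbifolds are never narrow, we obtain a finiteness theorem for arithmetic manifolds of bounded rank that does not rely on the short geodesic conjecture.

Our method comes from Vargas Pallete's bound for the volume of the convex core of a Schottky manifold \cite{VP19}, which has two ingredients. First, a linear isoperimetric inequality bounds the volume of each piece of the core by the area of its boundary, and Gauss--Bonnet controls that area. Second, a piece that is a solid torus need not be cut any further, so it costs no additional area. We apply the same two principles to the covers of a geometric limit. The solid tori are now Margulis tubes, which appear in the limit as cusps. Attaching them to a convex core enlarges the core and may bring new cusps into play, but it does not raise the bound on the area of the boundary. So the volume stays bounded and the process has to stop.

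Section \ref{sec:background} reviews earlier work and states the question and our answer. Section \ref{sec:prel} collects the facts we need about Kleinian groups, geometric limits and convex manifolds. In Section \ref{sec:bounds} we carry out the process just described and transfer its outcome to closed manifolds. We then use it to absorb the generators one at a time into a subgroup of infinite index, which is a contradiction.

\section{Background}\label{sec:background}

All hyperbolic manifolds are three-dimensional and orientable. They are complete and connected unless we say otherwise. We write $|\cdot|$ for volume and for area.

\begin{defi}\label{defi:isop}
Let $h>0$ and $0<V\leq\infty$. A hyperbolic manifold or orbifold $N$ is \emph{$(h,V)$-isoperimetric} if
\begin{equation}\label{eq:isop}
\int_N|\nabla u|\geq h\int_N|u|
\end{equation}
for every compactly supported Lipschitz function $u$ whose support has volume at most $V$.
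\end{defi}

By the coarea formula, this says that $|\partial D|\geq h|D|$ for all compact domains $D$ with $|D|\leq V$. If $N$ has finite volume, its \emph{Cheeger constant} $h(N)$ is the largest $h$ for which $N$ is $(h,|N|/2)$-isoperimetric. By Buser's inequality (\cite{Buser}, and \cite{Ledoux} for the noncompact case), a positive lower bound for the spectral gap $\lambda_1(N)$ of a hyperbolic manifold gives a positive lower bound for $h(N)$.

\noindent\textbf{Examples:}
\begin{enumerate}
\item The space $\HH$ is $(2,\infty)$-isoperimetric. This is the inequality used in \cite{VP19}.
\item The cyclic covers dual to the fiber of a hyperbolic surface bundle have bounded rank, and their Cheeger constants tend to $0$. If the bundle is arithmetic then so are all the covers. Hence arithmetic manifolds of bounded rank can be finite in number only up to commensurability.
\item The closed Dehn fillings of a fixed cusped manifold have bounded rank and volume, so their spectral gaps are bounded below \cite{Schoen}. There are infinitely many of them. Once short geodesics are allowed, a volume bound is therefore the natural conclusion.
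\end{enumerate}

With Heegaard genus in place of rank, a volume bound is known. Lackenby \cite{Lackenby} showed that $h(N)|N|$ is at most linear in the genus. However, the rank can be smaller than the genus \cite{Li}, and a generating set does not provide a sweepout by surfaces.

For the rank, Biringer and Souto \cite{BS11} proved that only finitely many closed hyperbolic $3$-manifolds have rank at most $k$, spectral gap at least $\delta$ and injectivity radius at least $\epsilon$. They deduced that the closed arithmetic manifolds with rank at most $k$ and injectivity radius at least $\epsilon$ lie in finitely many commensurability classes. Unpublished work of Agol on two-generator groups preceded theirs. The short geodesic conjecture, a weak form of Lehmer's conjecture, would make the last hypothesis automatic for arithmetic manifolds, though not for general ones. The later structure theorem of \cite{BS17} also assumes a lower bound on the injectivity radius. This leaves the following question.

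\begin{que}\label{que:main}
Do an upper bound for the rank and a positive lower bound for the Cheeger constant bound the volume? In particular, are there only finitely many commensurability classes of arithmetic hyperbolic $3$-manifolds of each rank?
\end{que}

Our main result answers both parts positively.

\begin{theorem}\label{thm:main}
For every $k\geq1$ and $h>0$ there is $V=V(k,h)<\infty$ such that no finite volume hyperbolic $3$-manifold of rank at most $k$ is $(h,V)$-isoperimetric. Consequently:
\begin{enumerate}
\item If $N$ has finite volume, $\rank(N)\leq k$ and $h(N)\geq h$, then $|N|<2V(k,h)$.
\item The arithmetic hyperbolic $3$-manifolds of rank at most $k$ lie in finitely many commensurability classes. Only finitely many of them are congruence manifolds.
\end{enumerate}
\end{theorem}

\noindent\textbf{Remark:} The converse of (1) for closed manifolds follows from J\o rgensen--Thurston theory \cite{Thurston} and from \cite{Schoen}. So a family of closed hyperbolic $3$-manifolds has bounded volume if and only if its ranks are bounded above and its spectral gaps are bounded away from zero.

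\section{Preliminary results}\label{sec:prel}

\begin{lem}\label{lem:cover}
Every cover of an $(h,V)$-isoperimetric manifold or orbifold is $(h,V)$-isoperimetric.
\end{lem}

\begin{proof}
Given $u$ on the cover, let $u_*$ be the sum of $|u|$ over the fibers. Then $\int u_*=\int|u|$ and $\int|\nabla u_*|\leq\int|\nabla u|$, and the support of $u_*$ has no more volume than that of $u$.
\end{proof}

Fix $\mu>0$ smaller than the Margulis constant. The \emph{thin part} of a hyperbolic manifold is the set of points that lie on an essential loop of length at most $\mu$. Its components are \emph{tubes}, which are metric neighborhoods of closed geodesics, and \emph{cusps}, which are quotients of horoballs by $\mathbb{Z}$ or $\mathbb{Z}^2$. A point is \emph{$\epsilon$-thick} if it lies on no essential loop shorter than $\epsilon$, and \emph{thick} if it is $\mu$-thick.

Our Kleinian groups are torsion free. For such a group $A$ we denote the limit set by $\Lambda(A)$, the domain of discontinuity by $\Omega(A)$, and the convex core of $\HH/A$ by $C(A)$. Take coordinates $(z,t)$ on the upper half-space, with a parabolic fixed point at $\infty$. A \emph{standard cusp neighborhood} in $(\HH\cup\Omega(A))/A$ is the quotient of $\{t>R\}$ if the stabilizer has rank two. It is the quotient of $\{t^2+(\operatorname{Im}z)^2>R^2\}$ if the stabilizer is generated by a real translation.

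\begin{theorem}[\cite{Bowditch}]\label{thm:GF}
For a Kleinian group $A$, not assumed finitely generated, the following are equivalent.
\begin{enumerate}
\item The thick points of $C(A)$ form a compact set.
\item $(\HH\cup\Omega(A))/A$ is the union of a compact set and finitely many standard cusp neighborhoods, which can be taken arbitrarily small.
\end{enumerate}
Such a group, called geometrically finite, is finitely generated.
\end{theorem}

The next statement combines the Tameness Theorem of Agol \cite{Agol04} and Calegari--Gabai \cite{CG} with a theorem of Canary \cite[Theorem A]{Canary}.

\begin{theorem}\label{thm:tame}
If a Kleinian group $A$ is finitely generated but not geometrically finite, then the bottom of the spectrum of the Laplacian on $\HH/A$ is $0$.
\end{theorem}

To see that solid tori cost no area we use the first $\ell^2$-Betti number $\bt$.

\begin{theorem}[Peterson--Thom {\cite[Theorem 5.6]{PT}}]\label{thm:PT}
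Let $A$ be an infinite subgroup of a countable group $A'$. If $A'$ is generated by elements $g$ for which $gAg^{-1}\cap A$ is infinite, then $\bt(A')\leq\bt(A)$.
\end{theorem}

Now let $N_i$ be closed hyperbolic manifolds with thick base points. A subsequence converges geometrically to a pointed hyperbolic manifold $M$, which we call a \emph{limit} of the $N_i$. This means that every compact domain $Z\subset M$ containing the base point has pointed embeddings $\varphi_i\colon Z\to N_i$, for large $i$, such that the pulled back metrics converge smoothly to the metric of $M$. A sequence of tubes $T_i\subset N_i$ is \emph{degenerating} if the lengths of their cores tend to $0$. We record the usual relation between such tubes and the cusps of $M$.

\begin{lem}\label{lem:limit}
Each cusp $P$ of $M$ determines a degenerating sequence $T_i(P)$. Given a compact domain $Z\subset M$, the maps $\varphi_i$ can be chosen with the following property. For every degenerating sequence $T_i$ and all large $i$, the set $\varphi_i^{-1}(T_i)$ is the union of the sets $Z\cap P$ over the cusps $P$ with $T_i(P)=T_i$.
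\end{lem}

\begin{proof}
Write $N_i=\HH/\Gamma_i$ and $M=\HH/G$, where $\Gamma_i\to G$ geometrically. A parabolic element of $G$ with fixed point $p$ is a limit of elements of $\Gamma_i$ whose translation lengths tend to $0$ and whose axes tend to $p$. By the Margulis lemma, the stabilizers of these axes converge geometrically to the stabilizer of $p$. Hence the corresponding lifted tubes converge to the lifted cusp at $p$. They are metric neighborhoods of geodesics, so the signed distance functions to their boundaries converge smoothly on compact sets to that of the horoball.

Conversely, suppose that lifts of a degenerating sequence meet a fixed compact set. Elements that move a point of this set by at most $\mu$ subconverge to a parabolic element of $G$, so these tubes arise as above. The assertion thus holds up to a $C^\infty$-small displacement of the finitely many surfaces $\partial P$ near $Z$. We remove the error by composing $\varphi_i$ with a diffeomorphism $C^\infty$-close to the identity.
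\end{proof}

A \emph{convex piece} over a closed hyperbolic manifold $N$ is a compact connected hyperbolic manifold $W$ with nonempty, locally convex boundary, together with a local isometry $f\colon W\to N$.

\begin{lem}\label{lem:convex}
The universal cover of a convex piece $W$ develops isometrically onto a closed convex set $D\neq\HH$, and $f_*\colon\pi_1W\to\pi_1N$ is injective but not surjective. Suppose that $f(\partial W)$ consists of $\epsilon$-thick points. If $1\neq\gamma\in\pi_1W$ and $d(z,D)=t>0$, then
\begin{equation}\label{eq:disp}
\sinh\frac{d(z,\gamma z)}{2}\geq\cosh t\,\sinh\frac{\epsilon}{2}.
\end{equation}
\end{lem}

\begin{proof}
The statement about the developing map is in \cite[I.1.4]{CEG}, and it implies injectivity. A cocompact group preserves no proper nonempty closed convex set, so $f_*$ is not onto.

In the hyperboloid model write $z=x\cosh t+n\sinh t$, where $x\in\partial D$ is the point nearest to $z$ and $n$ is a unit normal at $x$. Convexity gives $\langle n,\gamma x\rangle\leq0$, $\langle\gamma n,x\rangle\leq0$ and $\langle n,\gamma n\rangle\leq1$. Hence $\cosh d(z,\gamma z)\geq\cosh^2t\,\cosh d(x,\gamma x)-\sinh^2t$. Since $d(x,\gamma x)\geq\epsilon$, this is (\ref{eq:disp}).
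\end{proof}

\section{Bounds on volume}\label{sec:bounds}

We prove Theorem \ref{thm:main} in five steps. In the first three, $M=\HH/G$ is a fixed $(h,\infty)$-isoperimetric manifold. Note that $G$ need not be finitely generated.

\medskip
\noindent\textbf{\emph{Step 1. The isoperimetric bound for convex cores}}

Let $A<G$ be finitely generated and non-elementary. By Lemma \ref{lem:cover}, the manifold $\HH/A$ is $(h,\infty)$-isoperimetric, so it has infinite volume. Applying (\ref{eq:isop}) to $u^2$ shows that the bottom of its spectrum is at least $h^2/4$. By Theorem \ref{thm:tame}, $A$ is geometrically finite.

The boundary of a compact core of $\HH/A$ has Euler characteristic $2\chi(A)$. Removing the parabolic annuli and tori from it leaves a surface homeomorphic to $\Omega(A)/A$. If $C(A)$ has interior, then $\partial C(A)$ is a hyperbolic surface of the same type \cite{Thurston}. By Gauss--Bonnet both surfaces have area $-4\pi\chi(A)$.

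The compact core is aspherical and has the homotopy type of a finite $2$-complex. The $\ell^2$ Euler characteristic formula therefore gives $-\chi(A)\leq\bt(A)<\infty$. Truncating $C(A)$ far out in the cusps adds arbitrarily little boundary area, so the isoperimetric inequality applies to $C(A)$ itself. We obtain
\begin{equation}\label{eq:core}
|C(A)|\leq\frac{4\pi}{h}\,\bt(A),\qquad|\Omega(A)/A|\leq4\pi\,\bt(A).
\end{equation}
Estimates of this type for convex cores go back to Canary \cite{Canary}.

\medskip
\noindent\textbf{\emph{Step 2. Attaching cusps at no cost}}

Call a subgroup $A<G$ \emph{full} if it contains every maximal parabolic subgroup of $G$ that it meets nontrivially. Each cusp of $\HH/A$ then projects homeomorphically onto a cusp of $M$. Fullness is the kind of condition under which convex subgroups are known to survive Dehn filling (compare \cite{AGM}). The main point of this article is that it can always be arranged.

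\begin{prop}\label{prop:full}
Every finitely generated subgroup $A_0<G$ is contained in a full geometrically finite subgroup.
\end{prop}

\begin{proof}
Trivial and loxodromic cyclic groups are full, and a parabolic group lies in a maximal one, which is full. So assume that $A_0$ is non-elementary.

Suppose that a finitely generated group $A_j\supset A_0$ has been constructed. By Step 1 it has finitely many conjugacy classes of maximal parabolic subgroups. Choose representatives, and let $A_{j+1}$ be generated by $A_j$ and the maximal parabolic subgroups of $G$ that contain them. This group is finitely generated. Each new generator centralizes an infinite subgroup of $A_j$, so Theorem \ref{thm:PT} gives $\bt(A_{j+1})\leq\bt(A_j)$. Setting $b=\bt(A_0)$, we get from (\ref{eq:core}) that
\begin{equation}\label{eq:uniform}
|C(A_j)|\leq\frac{4\pi b}{h},\qquad|\Omega(A_j)/A_j|\leq4\pi b\qquad\text{for all }j.
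\end{equation}
The union $A=\bigcup_jA_j$ is full by construction. It remains to show that it is geometrically finite.

We first pass to the limit in (\ref{eq:uniform}). The limit sets $\Lambda(A_j)$ increase, and their union is dense in $\Lambda(A)$. Their convex hulls therefore exhaust the interior of the convex hull of $\Lambda(A)$. Also, on $\Omega(A)$ the Poincar\'e metrics of the domains $\Omega(A_j)$ increase to the Poincar\'e metric of $\Omega(A)$ \cite{Hejhal}. A Borel set that meets each $A$-orbit at most once meets each $A_j$-orbit at most once. Monotone convergence on fundamental sets for $A$ now shows that $C(A)$ has finite volume and that $\Omega(A)/A$ has finite area.

Thus $\Omega(A)/A$ is a finite union of surfaces of finite type. The nearest point retraction maps it continuously onto $\partial C(A)$. By Ahlfors' lemma \cite{Ahlfors}, each puncture has a neighborhood covered by a round disk that is invariant under a parabolic element. Points tending to the puncture therefore retract to points whose injectivity radius tends to $0$. It follows that for every $\epsilon>0$ the $\epsilon$-thick points of $\partial C(A)$ form a compact set.

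Let $x$ be a thick point of $C(A)$. If $x$ is within $\mu$ of $\partial C(A)$, then it is within $\mu$ of an $\epsilon$-thick boundary point, where $\epsilon$ depends only on $\mu$. Such points $x$ form a bounded set. Otherwise $x$ is the center of an embedded ball of radius $\mu/2$ inside $C(A)$, and these points form a bounded set because the volume is finite. By Theorem \ref{thm:GF}, $A$ is geometrically finite.
\end{proof}

\medskip
\noindent\textbf{\emph{Step 3. A convex set that contains the cusps}}

The cusps of $M$ will be replaced by whole tubes. So we need a convex set that contains whole cusps and differs from them only by a compact set.

\begin{lem}\label{lem:hull}
Let $A<G$ be geometrically finite, possibly elementary, and let $K\subset Q=\HH/A$ be compact and nonempty. There is a closed set $D\neq Q$ such that:
\begin{enumerate}
\item the preimage of $D$ in $\HH$ is the $1$-neighborhood of a convex set;
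\item $D$ contains $K$ and all the cusps of $Q$;
\item the complement of the cusps in $D$ has compact closure.
\end{enumerate}
\end{lem}

\begin{proof}
Inside each lifted cusp take the horoball whose $1$-neighborhood is that lifted cusp. Let $S$ be the union of these horoballs and the preimage of $K$. Let $H$ be the closed convex hull of $S$, and let $D$ be the projection of the $1$-neighborhood of $H$. Then (1) and (2) hold.

The set $S$ accumulates at infinity only on $\Lambda(A)$, and hence so does $H$. Since $Q$ has infinite volume, $\Omega(A)$ is nonempty, so $D\neq Q$. Moreover $H/A$ is closed in $(\HH\cup\Omega(A))/A$. By Theorem \ref{thm:GF}, to prove (3) it suffices to show that the part of $H$ over a small standard cusp neighborhood lies in the corresponding horoball. This is clear for a cusp of rank two.

For a cusp of rank one, normalize so that the horoball is $\{t\geq1\}$ and its stabilizer is generated by a real translation. The set $\Lambda(A)\setminus\{\infty\}$ lies in a horizontal strip, and the other horoballs have Euclidean diameter at most $1$. The preimage of $K$ is within bounded distance of the convex hull of $\Lambda(A)$, or is the union of the translates of a compact set if $A$ is elementary. So $S\cap\{t<1\}$ lies over a strip $|\operatorname{Im}z|\leq c$.

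The open half-balls of Euclidean radius $1$ centered at points with $|\operatorname{Im}z|>c+1$ thus miss $S$. Their complements are convex, so they also miss $H$. Therefore $H\cap\{t<1\}$ lies over the strip $|\operatorname{Im}z|\leq c+1$, and it misses the standard neighborhood once $R^2>1+(c+1)^2$.
\end{proof}

\medskip
\noindent\textbf{\emph{Step 4. Convex pieces over closed manifolds}}

From now on $N_i$ is a sequence of closed hyperbolic manifolds such that
\begin{equation}\label{eq:hyp}
\text{every limit of a subsequence of the }N_i\text{ is }(h,\infty)\text{-isoperimetric.}
\end{equation}
A sequence of subsets $X_i\subset N_i$ is \emph{confined} if for some $n$ each $X_i$ is covered by at most $n$ tubes and $n$ balls of radius $n$ with thick centers. Paths of bounded length are confined, and so are finite unions of confined sequences. A confined sequence may have unbounded diameter and volume. A sequence of convex pieces $f_i\colon W_i\to N_i$ is \emph{controlled} if the images $f_i(W_i)$ are confined and, for some $\epsilon>0$, all the sets $f_i(\partial W_i)$ consist of $\epsilon$-thick points.

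\begin{prop}\label{prop:piece}
Let $X_i\subset N_i$ be a confined sequence of connected sets. After passing to a subsequence, there are controlled convex pieces $f_i\colon W_i\to N_i$ and continuous maps $s_i\colon X_i\to W_i$ such that $f_i\circ s_i$ is the inclusion.
\end{prop}

\begin{proof}
Along a subsequence, each tube in the cover of $X_i$ is either degenerating or of bounded diameter. Adding balls and enlarging $n$, we may assume that all these tubes are degenerating and that each has one of the centers on its boundary. We may also assume that the distance between any two centers is bounded or tends to infinity. This sorts the centers into clusters, which determine limits $M^a=\HH/G^a$ for $1\leq a\leq m$.

Choose a ball in $M^a$ so large that its image in $N_i$ contains all the balls of the $a$-th cluster. Enlarge it to a compact connected domain $K^a$ with boundary transverse to the cusps. Call a cusp of $M^a$ \emph{marked} if it meets $K^a$. The union of $K^a$ and the marked cusps has finitely generated fundamental group. By Proposition \ref{prop:full}, it lifts homeomorphically to a cover $Q^a=\HH/A^a$ with $A^a$ full and geometrically finite. Call the cusps of $Q^a$ in this lift marked as well.

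Apply Lemma \ref{lem:hull} to the lift of $K^a$ to get $D^a\subset Q^a$. Let $E^a$ be the closure of the complement of the cusps in $D^a$, which is compact. Choose a compact domain $Z^a\subset M^a$ that contains $K^a$ and the projection of $E^a$ in its interior, and let $\varphi_i^a\colon Z^a\to N_i$ be as in Lemma \ref{lem:limit}. For large $i$ these embeddings have disjoint images. Let $\psi_i$ be the projection $Q^a\to M^a$ followed by $\varphi_i^a$; it is defined near $E^a$. If $\widetilde P$ is a cusp of $Q^a$ over $P$, then by fullness $\psi_i$ embeds $E^a\cap\widetilde P$ in $\partial T_i(P)$.

To build $W_i$, take the disjoint union of the following spaces:
\begin{itemize}
\item the sets $E^1,\ldots,E^m$;
\item one copy of each tube $T_i(P)$ with $P$ marked, shared by all the marked cusps that give this tube;
\item for each unmarked cusp $\widetilde P$ of each $Q^a$, lying over $P$, a separate copy of $T_i(P)$.
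\end{itemize}
Glue each set $E^a\cap\widetilde P$ to the corresponding copy by $\psi_i$. The compact sets glued to one copy are disjoint, because they come from distinct cusps of the $M^a$ and the $\varphi_i^a$ are injective with disjoint images. Define $f_i$ to be $\psi_i$ on each $E^a$ and the inclusion on each tube.

Near a point of $E^a$ the map $\psi_i$ carries cusps onto tubes. So there $W_i$ is identified with $D^a$, equipped with the metric pulled back by $\psi_i$. Near any other point $W_i$ is a tube. Hence $W_i$ is a compact manifold and $f_i$ is a local isometry. By Lemma \ref{lem:hull}(1), $\partial D^a$ is a $C^{1,1}$ surface with normal curvatures between $\tanh1$ and $\coth1$ almost everywhere. The pulled back metrics converge smoothly on a neighborhood of $E^a$, so these curvatures remain positive for large $i$. Tubes are convex too, and therefore $\partial W_i$ is locally convex.

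Each component of $W_i$ contains some $E^a$, and we claim that $E^a$ meets $\partial D^a$. Indeed $\partial D^a$ is nonempty, and a point of $\partial D^a\setminus E^a$ lies on some $\partial\widetilde P$. This surface is connected and meets $E^a$. So it contains a point of $E^a$ that is a limit of points of $\partial\widetilde P\setminus E^a\subset\partial D^a$, which proves the claim. Thus every component of $W_i$ has nonempty boundary and is a convex piece. The image of $W_i$ lies in the sets $\varphi_i^a(Z^a)$ and boundedly many tubes. The image of $\partial W_i$ lies in the sets $\varphi_i^a(Z^a)$ and the boundaries of tubes. So these pieces are controlled.

By Lemma \ref{lem:limit}, every tube in the cover of $X_i$ is $T_i(P)$ for a marked cusp $P$. Hence $X_i$ lies in the union of the sets $\varphi_i^a(K^a)$ and the tubes of the marked cusps. Define $s_i$ on these tubes by using the shared copies. On the rest of $\varphi_i^a(K^a)$ define it by using the lift of $K^a$ to $Q^a$. The two definitions agree on the boundaries of the tubes, so $s_i$ is continuous. Finally, we keep only the component of $W_i$ that contains $s_i(X_i)$.
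\end{proof}

\medskip
\noindent\textbf{\emph{Step 5. Absorbing the generators}}

This step adapts the method of shortest carrier graphs, developed by White \cite{White}, Kapovich--Weidmann \cite{KW} and Souto \cite{Souto}. We give the details because our convex pieces have unbounded diameter.

\begin{prop}\label{prop:rank}
If the closed manifolds $N_i$ satisfy (\ref{eq:hyp}), then their ranks are unbounded.
\end{prop}

\begin{proof}
Suppose that $\rank(N_i)\leq k$. A sequence of \emph{carriers of type $(p,q)$} consists of connected spaces $Y_i$ and $\pi_1$-surjective maps $f_i\colon Y_i\to N_i$ of the following form. The space $Y_i$ is obtained by attaching a finite graph to $p$ controlled convex pieces $W_i^1,\ldots,W_i^p$, and $f_i$ extends the maps of the pieces. Collapsing each piece to a vertex gives a graph $\overline Y_i$, which we require to have first Betti number $q$. Thus
\begin{equation}\label{eq:free}
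\pi_1Y_i=\pi_1W_i^1*\cdots*\pi_1W_i^p*F_q.
\end{equation}
Wedges of $k$ loops give carriers of type $(0,k)$. Choose a subsequence and carriers for which $p+2q$ is as small as possible.

Keep the pieces and $q$ fixed. Choose the graph with geodesic edges and with total length within $1$ of the infimum. We may assume that each vertex off the pieces has valence at least $3$, so that there are at most $3(p+q)$ edges. Along a further subsequence the graph $\overline Y_i$ is constant, and the length of each edge is bounded or tends to infinity. Let $B\subset\overline Y_i$ be the union of the bounded edges.

Suppose first that $B$ contains a cycle, or a path joining two different pieces. Then it contains one of the following:
\begin{itemize}
\item an arc that joins two different pieces and meets no other;
\item a cycle through exactly one piece;
\item a cycle through no piece.
\end{itemize}
Let $Y_i'\subset Y_i$ be the union of this arc or cycle with the pieces it meets. The sets $f_i(Y_i')$ are connected and confined, so Proposition \ref{prop:piece} lifts them to new controlled pieces $W_i'$. Replace $Y_i'$ by $W_i'$, and reattach the other edges using $s_i\circ f_i$. The map $f_i$ factors through the new space, which is therefore a carrier. Its type is $(p-1,q)$, $(p,q-1)$ or $(p+1,q-1)$ respectively. In each case $p+2q$ decreases, which is impossible.

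So each component of $B$ is a tree containing at most one piece. Delete these trees, sliding the ends of the other edges along them to the piece or to a single vertex, and straighten the edges again. All lengths change by a bounded amount. The resulting carriers have two properties. Every edge has length at least $L_i$, where $L_i\to\infty$. Also, no carrier with the same pieces and the same $q$ is shorter by more than a constant $C$. We will show that $f_i$ is $\pi_1$-injective for large $i$. All constants below are independent of $i$.

The universal cover of $Y_i$ is a tree of \emph{nodes} joined by edges, where a node is a lift of a piece or of a vertex off the pieces. The lift of $f_i$ maps each node isometrically onto a convex subset of $\HH$, and we measure distances in $\HH$. Let $e=[x,y]$ and $e'=[x',y']$ be distinct edges leaving a node $D$, parametrized by arc length from $x$ and $x'$.

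\smallskip
(a) \emph{For all $t$ we have $d(e(t),D)\geq t-C$, and likewise for $e'$.}

Otherwise we replace the initial segment of the edge by the shortest path from $D$ to $e(t)$. This shortens the carrier by more than $C$.

\smallskip
(b) \emph{There is $C_1$ such that if $t,t'\leq L_i/3$ and $d(e(t),e'(t'))\leq2$, then $t\leq C_1$.}

Suppose that $e$ and $e'$ project to different oriented edges of $Y_i$. Their initial segments then project to segments with disjoint interiors. Slide the end of $e$ across $D$ and along $e'$ to $e'(t')$, and use the segment $[e'(t'),e(t)]$ as its new initial part. This shortens the carrier by at least $t-2$, so $t\leq C+2$.

Otherwise $D$ is the lift of a piece, and $e'=\gamma e$ for some $\gamma\neq1$ in its stabilizer. By (a) we have $|t-t'|\leq C+2$, so $\gamma$ moves $e(t)$ by at most $C+4$. Since $d(e(t),D)\geq t-C$ and the pieces are controlled, inequality (\ref{eq:disp}) bounds $t$.

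\smallskip
(c) \emph{There is $C_2$ such that, for large $i$, the broken geodesic through $y,x,x',y'$ has length at most $d(y,y')+C_2$.}

Fix $t_0>\max(C_1,C+2)$, and take $i$ so large that $t_0+C+2\leq L_i/3$. Each side of a geodesic quadrilateral in $\HH$ lies within $2$ of the other three. By (a), the point $e(t_0)$ is not within $2$ of $[x,x']\subset D$. By (a) and (b), it is not within $2$ of $e'$. So it is within $2$ of $[y,y']$.

Put $r=t_0+2$. We have found $\bar x\in[y,y']$ within $r$ of $x$, and symmetrically $\bar x'\in[y,y']$ within $r$ of $x'$. If $\bar x\in[y,\bar x']$, then the length is at most $d(y,y')+4r$. Otherwise $\bar x'\in[y,\bar x]$, so $\bar x'$ is within $r$ of some point $e(s)$. Then $d(e(s),D)\leq2r$, and (a) gives $s\leq C+2r$. Hence $d(\bar x,\bar x')\leq C+4r$, and the length is at most $d(y,y')+2(C+4r)+4r$.

\smallskip
An element of $\pi_1Y_i$ that fixes a node is conjugate into the group of a piece. If it is nontrivial, then so is its image, by Lemma \ref{lem:convex}. Any other element translates a bi-infinite reduced path of edges. Join consecutive edges of this path by geodesics in the nodes. By (c), every subpath of length at most $L_i$ is a $(1,C_2)$-quasigeodesic in $\HH$. For large $i$, the local-to-global principle \cite[Chapter 3]{CDP} shows that the whole path is a quasigeodesic. In particular it is unbounded, so the element has nontrivial image.

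Thus $f_i$ induces an isomorphism from the free product (\ref{eq:free}) onto $\pi_1N_i$. The latter group is one-ended, so it must equal one of the factors $\pi_1W_i^j$. This contradicts Lemma \ref{lem:convex}.
\end{proof}

\medskip
\noindent\textbf{Proof of Theorem \ref{thm:main}}: Suppose that for some $k$ and $h$ no such $V$ exists. Then for each $i$ there is an $(h,i)$-isoperimetric manifold $N_i'$ of finite volume and rank at most $k$. If $N_i'$ is closed, set $N_i=N_i'$. Otherwise, Thurston's Dehn filling theorem \cite{Thurston} gives a closed filling $N_i$ whose $(1/i)$-thick points lie in a domain with a $(1+1/i)$-bi-Lipschitz embedding into $N_i'$. In both cases $\rank(N_i)\leq k$.

A compactly supported Lipschitz function on a limit of the $N_i$ can be transferred to $N_i'$ with distortion tending to $1$, and its support eventually has volume less than $i$. So the $N_i$ satisfy (\ref{eq:hyp}), contrary to Proposition \ref{prop:rank}. This proves the first assertion, and (1) follows from the definition of $h(N)$.

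For (2), let $N$ be arithmetic of rank at most $k$. It covers the orbifold $O$ of a maximal arithmetic lattice. Maximal arithmetic lattices are congruence groups, and congruence quotients of $\HH$ have $\lambda_1\geq3/4$ (\cite{Vigneras,BuSa}; see \cite{Agol06,ABSW}). So $O$ is finitely covered by a congruence manifold, whose Cheeger constant is at least a universal constant $h_0>0$ by Buser's inequality. Taking preimages of domains shows that $h(O)\geq h_0$.

By Lemma \ref{lem:cover}, $N$ is $(h_0,|O|/2)$-isoperimetric, and so $|O|<2V(k,h_0)$. By Borel's theorem \cite{Borel} there are only finitely many arithmetic $3$-orbifolds of bounded volume. Hence only finitely many commensurability classes occur. If $N$ is itself a congruence manifold, then $h(N)\geq h_0$, and we apply (1) and Borel's theorem to $N$.
\qed

\begin{remark}
Without an isoperimetric inequality, the groups $A_j$ of Step 2 need not stabilize. Consider a product $S\times\mathbb{R}$ from which two filling curves have been drilled alternately at all integer levels, and start from the group of a fiber. Each round of attached cusps exposes the next one. The boundaries of the convex cores keep the same area while their volumes tend to infinity. A lower bound on the injectivity radius excludes this example by excluding cusps from the limits. Step 2 shows that the Cheeger constant already excludes it.
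\end{remark}

Because it passes to geometric limits, our proof does not compute $V(k,h)$. It also uses that the groups are torsion free, since (\ref{eq:disp}) fails along the axis of an elliptic element.

\begin{que}
Can $V(k,h)$ be made explicit? Does Theorem \ref{thm:main} hold for orbifolds?
\end{que}

Finally, McMullen has conjectured that the rank of a closed hyperbolic $3$-manifold bounds the radius of any embedded ball. This is known when the injectivity radius is bounded below \cite{BS17}. Theorem \ref{thm:main} gives it when the Cheeger constant is bounded below, but we do not prove it in general.

\begin{que}
When the groups $A_j$ of Step 2 do not stabilize, can the boundaries of their convex cores be followed through the closed manifold so as to prove McMullen's conjecture?
\end{que}

\end{document}
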